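\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem*{lemma*}{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title{Endpoint regularity of the roots of complex polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider curves of monic complex polynomials of degree $n\ge2$. If the derivatives of order $n-1$ of the coefficients have bounded variation, then every continuous root is absolutely continuous and its derivative lies in weak $L^{n/(n-1)}$, with a scale invariant bound. Already for $C^{n-1,1}$ coefficients this solves open problems of Ghisi and Gobbino and of Parusi\'nski and Rainer. The result comes from a distribution inequality which holds for arbitrary continuous coefficients. We show that coefficients in a Besov space $B^s_{p,q}$, $1\le p,q\le\infty$, guarantee absolutely continuous roots if and only if $s>n$, or $s=n$ and $q\le p$. For H\"older coefficients of order $1<s\le n$ the roots have finite $n/s$-variation, which is best possible. Applications concern the stability of the roots, several parameters, and eigenvalues of matrices.
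\end{abstract}

\maketitle

\section{Introduction}

Let $I\subseteq\R$ be a compact interval, let $n\ge2$, and let
\[
P_{a(t)}(z)=z^n+\sum_{j=1}^n(-1)^ja_j(t)z^{n-j},\qquad t\in I,
\]
be a curve of polynomials with continuous coefficients $a=(a_1,\dots,a_n):I\to\C^n$. Its roots can be arranged as $n$ continuous functions \cite[II.5.2]{Kato}. We ask how much regularity of $a$ makes these functions absolutely continuous, and how integrable their derivatives then are. We write $p'=p/(p-1)$, and $L^{p,\infty}$ denotes the weak Lebesgue space.

If all roots are real, then $C^n$ coefficients give Lipschitz roots, by Bronshtein \cite{Br}. For complex roots this fails, as $z^n-t$ shows. Absolute continuity was first proved for radicals \cite{CJS,Ta} and in degrees $2$ and $3$ \cite{Sp}. Rainer \cite{Ra} obtained it in every degree for $C^\infty$ curves whose roots do not meet of infinite order, and he asked for the optimal assumptions. Ghisi and Gobbino \cite{GG} showed that continuous $n$th roots of $C^{n-1,1}$ functions have derivatives in $L^{n',\infty}$. They posed the same statement for general polynomials as an open problem.

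Parusi\'nski and Rainer \cite{PR16} removed the genericity condition of \cite{Ra}; see also \cite{COP}. In \cite{PR18} they proved that for $a\in C^{n-1,1}$ every continuous root belongs to $W^{1,p}$ for all $p<n'$. To our knowledge this is the strongest result so far (cf.\ \cite{PR26}). It leaves open the weak endpoint estimate and the existence of a scale invariant bound; see \cite[Open Problems 1 and 2]{PR18} and \cite[Open Problems 4.5 and 4.6]{PR23}.

In this paper we solve these problems, under a weaker hypothesis. Suppose that the $a_j^{(n-1)}$ have bounded variation, for instance $a\in W^{n,1}$, and that $|a_j|\le\rho^j$. Theorem \ref{BV} states that every continuous root $\la$ is absolutely continuous and
\[
\|\la'\|_{L^{n',\infty}(I)}\le C(n)\max_{1\le j\le n}\rho^{1-j/n}
\Big(\frac{\osc_Ia_j}{|I|}+|I|^{n-2}\Var_I a_j^{(n-1)}\Big)^{1/n}.
\]
For $z^n-g(t)$ this contains the corresponding bound of \cite{GG}.

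The underlying result is theorem \ref{main}. To any continuous $a$ we attach a function $w$ which measures how well $a$ is locally approximated by polynomials. If $w\in L^1$, then $\la$ is absolutely continuous and
\[
|\{|\la'|>r\}|\le C(n)\int_I\min\{1,w(t)/r\}^{n'}\,dt\qquad\text{for all }r>0.
\]
The method also covers the range between the H\"older estimate of Ostrowski \cite{Os} and absolute continuity: H\"older coefficients of order $1<s\le n$ give roots of finite $n/s$-variation (theorem \ref{Hol}).

The proof is an induction on the degree by rescaling and splitting. This scheme goes back to \cite{AKLM,Ra}, and we use it in the uniform version of \cite{PR18}. There are two new ingredients. The first is a weak type inequality for a single function, proved in section \ref{single}, which takes the place of the theorem of \cite{GG}. The second appears in section \ref{AC}. A proper factor of $P_a$ satisfies the estimate with an exponent strictly larger than $n'$, and this surplus allows us to add up the local estimates without loss.

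In section \ref{opt} we determine all Besov spaces with indices in $[1,\infty]$ that guarantee absolutely continuous roots. This answers the question of \cite{Ra} within that scale. In particular, the Zygmund class of order $n$, which is strictly larger than $C^{n-1,1}$, suffices.

Applications are given in section \ref{appl}. There we extend the continuous dependence of the roots on the coefficients, proved in \cite{PR24} for the $C^n$ topology, to the $W^{n,1}$ topology.

\section{Preliminaries}

\subsection{Notation}\label{not}
All intervals are compact and have positive length, and $\C^N$ carries the maximum norm. For continuous $f:J\to\C^N$ we put
\[
\|f\|_J=\max_J|f|,\quad \osc_Jf=\max_{t_1,t_2\in J}|f(t_1)-f(t_2)|,\quad E_k(f;J)=\min_{\deg\pi\le k}\|f-\pi\|_J,
\]
where $\pi$ ranges over polynomial maps. For $\deg\pi\le k$ and $J_1\subseteq J$ we have the classical inequalities
\begin{equation}\label{markov}
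\|\pi'\|_J\le C(k)\,|J|^{-1}\|\pi\|_J,\qquad \|\pi\|_J\le C(k)\,(|J|/|J_1|)^k\|\pi\|_{J_1}.
\end{equation}

Every root of $P_a$ has modulus at most $2\max_j|a_j|^{1/j}$. If $\|a\|_J\le B$ and $\la$ is a continuous root of $P_a$ on $J$, then Ostrowski's estimate holds:
\begin{equation}\label{ostr}
\osc_J\la\le C(n,B)\,(\osc_Ja)^{1/n}.
\end{equation}
Indeed, $|P_{a(t_0)}(\la(t))|\le C\osc_Ja$ for $t_0,t\in J$. So the connected set $\la(J)$ lies in the union of $n$ discs of radius $(C\osc_Ja)^{1/n}$.

For $0<\ga\le1$ and continuous $\la:I\to\C$ we define the lower semicontinuous function
\[
D^I_\ga\la(t)=\sup_{t\in J\subseteq I}\frac{(\osc_J\la)^{1/\ga}}{|J|}.
\]
Then
\begin{equation}\label{control}
(\osc_J\la)^{1/\ga}\le\int_JD^I_\ga\la\qquad\text{for all }J\subseteq I.
\end{equation}
In particular, if $D_1^I\la\in L^1(I)$, then $\la$ is absolutely continuous and $|\la'|\le D^I_1\la$ almost everywhere.

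\subsection{Splitting}\label{split}
A factorization of a monic polynomial into two coprime monic factors extends holomorphically to all nearby monic polynomials, since the Jacobian of multiplication is the resultant (cf.\ \cite[3.4]{AKLM}). The set
\[
\Sigma=\{c\in\C^n:c_1=0,\ |c|=1\}
\]
is compact, and $P_c$ has at least two distinct roots for each $c\in\Sigma$. Hence, as in \cite{PR18}, there are $\de=\de(n)\in(0,1)$ and finitely many closed polydiscs $X$ with the following properties.
\begin{enumerate}
\item Every polydisc of radius $\de$ centered in $\Sigma$ lies in one of the $X$.
\item Near each $X$ there are holomorphic maps $\psi_1,\psi_2$ such that $P_c=P_{\psi_1(c)}P_{\psi_2(c)}$, with coprime factors of positive degree.
\end{enumerate}

\subsection{Distribution inequalities}\label{dist}
Let $F,w:I\to[0,\infty]$ be measurable and $1<p<\infty$. We write $F\prec_pw$ if
\[
|\{F>r\}|\le C\int_I\min\{1,w/r\}^p\qquad\text{for all }r>0.
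\]
The constant $C$ will depend only on the parameters named in the statement at hand, and never on $I$. The relation holds if $F\le Cw$. It is preserved under finite sums on the left and under constant factors on either side.

\begin{lemma*}
Suppose that $F\prec_pw$.
\begin{enumerate}
\item We have $\|F\|_{L^{p,\infty}}\le C\|w\|_{L^p}$, and $\|F\|_{L^q}\le C\|w\|_{L^q}$ for $1\le q<p$.
\item If $H\prec_qF$ for some $q>p$, then $H\prec_pw$.
\end{enumerate}
\end{lemma*}

\begin{proof}
The first inequality in (1) is immediate. The second follows by Fubini's theorem from $\int_0^\infty r^{q-1}\min\{1,w/r\}^p\,dr=Cw^q$. For (2) note that
\[
\int_I\min\{1,F/r\}^q=q\int_0^1x^{q-1}|\{F>xr\}|\,dx\le C\int_0^1x^{q-1-p}\,dx\int_I\min\{1,w/r\}^p.\qedhere
\]
\end{proof}

\subsection{Gauges}\label{gauge}
Let $s>1$ and let $k\ge1$ be an integer. For continuous $f:I\to\C^N$ put
\[
M_{s,k}f(t)=\max\Big\{\frac{\osc_If}{|I|^s},\ \sup_{t\in J\subseteq I}\frac{E_k(f;J)}{|J|^s}\Big\}.
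\]
This is a variant of the maximal functions of Calder\'on and Scott \cite{CS} and of DeVore and Sharpley \cite{DS}. A measurable function $w:I\to[0,\infty]$ is called an \emph{$(s,k)$-gauge} for $f$ on $I$ if $M_{s,k}f\le w^s$ everywhere.

\begin{lemma*}
Let $\|f\|_I\le B$ and let $w$ be an $(s,k)$-gauge for $f$.
\begin{enumerate}
\item If $1<\sigma\le s$, then $Cw$ is a $(\sigma,k)$-gauge for $f$.
\item We have $\osc_Jf\le C|J|\,w(t)$ whenever $t\in J\subseteq I$.
\item If $f(I)$ lies in a compact convex set $X$ and $\psi$ is a holomorphic map defined near $X$, then $Cw$ is an $(s,k\lceil s\rceil)$-gauge for $\psi\circ f$.
\end{enumerate}
The constants depend only on $N,s,k,B$ and, in $(3)$, on $X$ and $\psi$.
\end{lemma*}

\begin{proof}
(1) If $0\le x\le2B$ and $x\le y^s$, then $x\le(2B)^{1-\sigma/s}y^\sigma$.

(2) This is the usual argument for Marchaud's inequality. We may assume $0<w(t)<\infty$. Choose intervals $J=J_0\subseteq\dots\subseteq J_m=I$ whose lengths double at each step, except that the last ratio may be smaller. Let $\pi_i$ be a best approximation to $f$ on $J_i$, with error $e_i$. By \eqref{markov},
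\[
\|\pi_i'-\pi_{i+1}'\|_{J_i}\le Ce_{i+1}/|J_{i+1}|,\qquad\|\pi_m'\|_I\le C\osc_If/|I|.
\]
With $x_i=|J_i|w(t)$ we have $e_i\le C\min\{1,x_i^s\}$ and $\osc_If\le C\min\{1,x_m^s\}$. Since $s>1$,
\[
\frac{\osc_Jf}{|J|}\le\frac{2e_0}{|J|}+\|\pi_0'\|_J\le Cw(t)\sum_{i=0}^m\min\{x_i^{-1},x_i^{s-1}\}\le Cw(t).
\]

(3) Clearly $\osc_I(\psi\circ f)\le C\osc_If$. Let $t\in J$, and let $\pi$ be a best approximation to $f$ on $J$, so that $\|\pi\|_J\le2B$. Let $T$ be the Taylor polynomial of $\psi$ at $f(t)$ of degree $\lceil s\rceil-1$. Then $\deg(T\circ\pi)\le k\lceil s\rceil$. By (2) and since $f$ is bounded,
\[
\|\psi\circ f-T\circ\pi\|_J\le C(\osc_Jf)^{\lceil s\rceil}+CE_k(f;J)\le C(|J|w(t))^s.\qedhere
\]
\end{proof}

\subsection{Function spaces}\label{spaces}
We denote by $B^s_{p,q}$ and $F^s_{p,q}$ the restrictions to $I$ of the Besov and Triebel--Lizorkin spaces on $\R$. The H\"older--Zygmund class $B^s_{\infty,\infty}$ contains $C^{l,\alpha}$ if $l+\alpha=s$. We shall use two known facts, valid for $k\ge s$.
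\begin{enumerate}
\item If $f\in B^s_{\infty,\infty}$, then $M_{s,k}f$ is bounded. This is Whitney's inequality, which bounds $E_k(f;J)$ by the differences of order $k+1$ of $f$ on $J$; see \cite[Ch.~6]{DL}.
\item If $f\in F^s_{p,\infty}$ with $1/s<p<\infty$, then $M_{s,k}f\in L^p(I)$. This is part of the characterization of $F^s_{p,\infty}$ by local oscillations \cite[3.5.1]{Tr}.
\end{enumerate}

\section{A weak type inequality for a single function}\label{single}

\subsection{Critical intervals}
Let $A\ge2$ be an integer. The \emph{$A$-adic grid} consists of $I$ and of all intervals obtained from $I$ by repeated division into $A$ equal parts. Thus each grid interval $Q$ has $A$ children and, unless $Q=I$, a parent $\hat Q$.

Fix $0<\de\le1$ and a continuous function $g:I\to\C$. A grid interval $Q$ is called \emph{critical} for $g$ if
\[
\osc_Qg\ge\de\min_Q|g|.
\]
A grid interval which contains a critical one is critical. For $s>1$ we put
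\[
G_g(t)=\sup\big\{\|g\|_Q^{1/s}/|Q|:Q\text{ is critical},\ t\in Q\big\},\qquad\sup\emptyset=0.
\]

\begin{proposition}\label{key}
Given $s,k,\de$, there is an integer $A$ with the following property. Let $w$ be an $(s,k)$-gauge for $g$, and assume that $s\ge2$ or that $w$ is constant. Then $G_g\prec_{s'}w$, with a constant depending only on $s,k,\de$.
\end{proposition}

\begin{proof}
Replacing $g$ and $w$ by $g/r^s$ and $w/r$, we may assume $r=1$. Call a critical interval $Q$ \emph{large} if $\|g\|_Q>|Q|^s$. We have to show that the union of the large intervals has measure at most $CW$, where $W=\int_I\min\{1,w\}^{s'}$.

Put
\[
d=1+1/\de,\qquad\kappa=8d+1,\qquad N_0=k(8dk+2),\qquad\theta=1/(s-1),
\]
and fix $0<\eta<1/(24d)$ with $N_0\eta^\theta\le1/2$. Below we choose first $A$ large and then $\ep\in(0,1/(4d))$ small, depending only on $s,k,\de$.

For a grid interval $Q$ let $Q^*$ be the set of points of $I$ within distance $\kappa|Q|$ of $Q$. Let $\pi_Q$ be a best approximation of degree $\le k$ to $g$ on $Q^*$, with error $e_Q$. We write
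\[
L_Q=\|g\|_Q/|Q|,\qquad w_Q=\inf_Qw,\qquad\nu_Q=w_Q^{s'}|Q|.
\]
Critical intervals satisfy $\|g\|_Q\le d\osc_Qg$, and large intervals satisfy $|Q|<L_Q^\theta$. Since $w$ is a gauge,
\begin{equation}\label{eQ}
e_Q\le C(|Q|w_Q)^s,\qquad\text{that is,}\qquad(e_Q/|Q|)^\theta\le C\nu_Q.
\end{equation}

Let $\cF$ be the family of all critical $Q$ with $w_Q\le1$ and $e_Q<\ep\|g\|_Q$. If $Q$ is large and $Q\notin\cF$, then either $w_Q>1$ or $\ep|Q|^s<e_Q$. By \eqref{eQ}, in both cases $w\ge c$ on $Q$, for a constant $c>0$. So these intervals cover a set of measure at most $CW$. It remains to treat the large members of $\cF$.

Let $Q\in\cF$ and let $S$ be a child of $Q$. Then $\frac12\|g\|_Q\le\|\pi_Q\|_Q\le2\|g\|_Q$, $S^*\subseteq Q^*$, and $e_S\le e_Q$. By \eqref{markov} there is $C_1=C_1(k,\de)$ such that
\begin{equation}\label{der}
\|\pi_Q'\|_{Q^*}\le C_1L_Q,\qquad\|\pi_Q''\|_{Q^*}\le\frac{C_1L_Q}{|Q|},\qquad\|\pi_S'-\pi_Q'\|_{S^*}\le\frac{C_1Ae_Q}{|Q|}.
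\end{equation}
Also by \eqref{markov}, $\|g\|_S\ge(c(k)A^{-k}-\ep)\|g\|_Q$. For small $\ep$ this gives $\|g\|_S>0$ and $e_Q\le\|g\|_S/(4d)$, which holds for $S=Q$ as well. If $S$ is critical, then $\|g\|_S\le d\,(|S|\,\|\pi_Q'\|_S+2e_Q)$. Consequently,
\begin{equation}\label{LS}
0<L_S\le2d\|\pi_Q'\|_S\le2dC_1L_Q\quad\text{if $S=Q$ or $S$ is a critical child of $Q$.}
\end{equation}

\smallskip\noindent
(1) \emph{We have $\sum_{Q\in\cF}\nu_Q\le AW$.}

For $Q\in\cF$ choose a child $S(Q)$ with $\|g\|_{S(Q)}=\|g\|_Q$. Then $L_{S(Q)}=AL_Q$. If $A>2dC_1$, then \eqref{LS} shows that $S(Q)$ is not critical. Its parent is critical, so $S(Q)$ is a maximal noncritical grid interval. Hence the intervals $S(Q)$, $Q\in\cF$, do not overlap. Finally, $\nu_Q\le A\int_{S(Q)}\min\{1,w\}^{s'}$, because $w_Q\le1$.

\smallskip\noindent
(2) \emph{Each $Q\in\cF$ has at most $N_0$ critical children.}

Let $S$ be a critical child and let $|\pi_Q'|$ attain its maximum over $S$ at $t$. By \eqref{LS}, $\pi_Q'(t)\ne0$ and
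\[
|\pi_Q(t)|\le2\|g\|_S\le4d\,|S|\,|\pi_Q'(t)|.
\]
The quotient $\pi_Q'/\pi_Q$ is the sum of $1/(t-z)$ over the complex zeros $z$ of $\pi_Q$, of which there are at most $k$. So $t$ is within distance $4dk|S|$ of a zero. Each zero accounts for at most $8dk+2$ children.

\smallskip
We call $Q\in\cF$ \emph{linear} if there is $\beta\in\C\setminus\{0\}$ with $|\pi_Q'-\beta|\le|\beta|/2$ on $Q^*$. In that case $L_Q\le3d|\beta|$, by \eqref{LS}. Put $h=|Q|/A$. For $\ep\le1/(24dA)$ we get $e_Q\le|\beta|h/8$, and therefore
\begin{equation}\label{lin}
|g(t_1)-g(t_2)-\beta(t_1-t_2)|\le|\beta|\Big(\frac{|t_1-t_2|}2+\frac h4\Big),\qquad t_1,t_2\in Q^*.
\end{equation}

\smallskip\noindent
(3) \emph{Let $S\in\cF$ be a child of $Q\in\cF$. If $L_S>\eta L_Q$ or if $Q$ is linear, then $S$ is linear.}

Suppose that $L_S>\eta L_Q$. By \eqref{LS} there is $t_0\in S$ such that $\beta=\pi_Q'(t_0)$ satisfies $|\beta|\ge\eta L_Q/(2d)$. By \eqref{der}, on $S^*$ we have
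\[
|\pi_S'-\beta|\le C_1A\ep L_Q+(\kappa+1)C_1L_Q/A.
\]
This is at most $|\beta|/2$ if $A$ is large and then $\ep$ is small. So $S$ is linear.

If $Q$ is linear with slope $\beta$, apply \eqref{lin} to the endpoints of $S$. This gives $2\|g\|_S\ge|\beta|h/4$. Hence $L_S\ge|\beta|/8\ge L_Q/(24d)>\eta L_Q$, and the first case applies.

\smallskip
Now $A$ and $\ep$ are fixed. For linear $Q_0$ let $\cF(Q_0)$ be the set of grid intervals $Q\subseteq Q_0$ such that $Q$, $Q_0$, and all grid intervals between them belong to $\cF$. All members of $\cF(Q_0)$ are linear, by (3).

\smallskip\noindent
(4) \emph{The large members of $\cF(Q_0)$ cover a set of measure at most}
\[
C\Big(L_{Q_0}^\theta+\sum_{Q\in\cF(Q_0)}\nu_Q\Big).
\]

We first show that the union $U_h$ of the members of length $h$ has diameter at most $\kappa h$. This is clear for $h=|Q_0|$. Assume it for $Ah$, and let $Q$ be a member of length $Ah$, with slope $\beta$. Then $U_h\subseteq U_{Ah}\subseteq Q^*$. By \eqref{lin}, the oscillation of $g$ on each member of length $h$ is at most $2|\beta|h$. These members are critical, so $|g|\le2d|\beta|h$ on $U_h$. A second application of \eqref{lin} gives $|t_1-t_2|/2\le4dh+h/4$ for $t_1,t_2\in U_h$. This proves the assertion.

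Let $J$ be a longest large member of $\cF(Q_0)$, if there is one. The large members then cover a set of measure at most $\kappa|J|\sum_{i\ge0}A^{-i}\le2\kappa|J|$. By \eqref{LS} and \eqref{der},
\[
|J|^{s-1}<L_J\le2d\|\pi_J'\|_J\le C\Big(L_{Q_0}+\sum_{J\subsetneq Q\subseteq Q_0}\frac{e_Q}{|Q|}\Big).
\]
We raise this to the power $\theta$. If $s\ge2$, then $x\mapsto x^\theta$ is subadditive, and (4) follows from \eqref{eQ}. If $w$ is constant, then \eqref{eQ} bounds the sum by a geometric series, and so by $Cw^s|Q_0|^{s-1}=C\nu_{Q_0}^{s-1}$. Again (4) follows.

\smallskip\noindent
(5) \emph{Summation.}

Call $Q\in\cF$ a \emph{top} if $Q=I$ or $\hat Q\notin\cF$. If $Q=I$, then $\|g\|_Q\le d\osc_Ig\le d(|Q|w_Q)^s$. For any other top, $\hat Q$ is critical and $w_{\hat Q}\le w_Q\le1$. As $\hat Q\notin\cF$, we obtain
\[
\|g\|_Q\le\|g\|_{\hat Q}\le e_{\hat Q}/\ep\le C(|Q|w_Q)^s.
\]
Thus $L_Q^\theta\le C\nu_Q$ for every top. By (1), the sum of $L_Q^\theta$ over all tops is at most $CW$.

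Let $\cN$ be the set of members of $\cF$ that are not linear. If $Q\in\cN$ is not a top, then $\hat Q\in\cN$ and $L_Q\le\eta L_{\hat Q}$, by (3). With (2) we get
\[
\sum_{Q\in\cN}L_Q^\theta\le CW\sum_{i\ge0}(N_0\eta^\theta)^i\le CW.
\]
In particular, the large members of $\cN$ cover a set of measure at most $CW$.

Let $\cL$ be the set of linear intervals which are tops or have their parent in $\cN$. By (2) and \eqref{LS}, also $\sum_{Q_0\in\cL}L_{Q_0}^\theta\le CW$. The family $\cF\setminus\cN$ is the disjoint union of the families $\cF(Q_0)$, $Q_0\in\cL$. Summing (4) over $\cL$ and using (1) completes the proof.
\end{proof}

\section{Absolute continuity of the roots and the endpoint estimate}\label{AC}

\begin{proposition}\label{ind}
Let $n\ge2$, $1<s\le n$, and $\ga=s/n$. Let $a:I\to\C^n$ be continuous with $\|a\|_I\le B$, and let $w$ be an $(s,k)$-gauge for $a$. Assume that $s=n$ or that $w$ is constant. Then every continuous root $\la$ of $P_a$ satisfies
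\[
D^I_\ga\la\prec_{s'}w,
\]
with a constant depending only on $n,s,k,B$.
\end{proposition}

\begin{proof}
We use induction on $n$, with $\ga$ fixed and $k,B,I$ arbitrary. Put $\sigma=\ga(n-1)<s$. Let $q=\sigma'$ if $\sigma>1$ and $q=2s'$ otherwise. In both cases $q>s'$.

\smallskip\noindent
(1) \emph{Lower degree.} Let $K$ be an interval and let $b:K\to\C^m$, $m<n$, be continuous with $\|b\|_K\le B_1$. Let $v$ be an $(s,k_1)$-gauge for $b$ on $K$, which is constant if $s<n$. We claim that each continuous root $\mu$ of $P_b$ satisfies
\[
D^K_\ga\mu\prec_qv\quad\text{on }K,
\]
with a constant depending only on $n,s,k_1,B_1$.

After multiplying $P_b$ by a power of $z$ we may assume $m=n-1$. If $\sigma\le1$, then \eqref{ostr} and lemma \ref{gauge}(2) give
\[
(\osc_J\mu)^{1/\ga}\le C(\osc_Jb)^{1/\sigma}\le C\osc_Jb\le C|J|v(t),\qquad t\in J\subseteq K.
\]
So $D^K_\ga\mu\le Cv$. This is the only case which occurs for $n=2$. If $\sigma>1$, then $Cv$ is a $(\sigma,k_1)$-gauge by lemma \ref{gauge}(1), and $\sigma=n-1$ if $s=n$. The claim is then the induction hypothesis.

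\smallskip\noindent
(2) \emph{Reduction to $a_1=0$.} The function $\la-a_1/n$ is a root of $P_{\tilde a}$, where $\tilde a$ is a polynomial function of $a$ and $\tilde a_1=0$. By lemma \ref{gauge}(3), $Cw$ is a gauge for $\tilde a$, with a larger $k$. By lemma \ref{gauge}(2) and $1/\ga\ge1$, we have $D_\ga^Ia_1\le Cw$. So we may assume $a_1=0$.

Take $\de$ from \ref{split} and the $A$-adic grid from proposition \ref{key}. Put
\[
R(t)=\max_j|a_j(t)|^{1/j},\qquad G=\max_jG_{a_j}.
\]
Then $|\la|\le2R\le C$, and $G\prec_{s'}w$ by proposition \ref{key}. We call a grid interval $Q$ \emph{calm} if
\[
\osc_Qa_j<\de\min_QR^j\qquad\text{for all }j.
\]

\smallskip\noindent
(3) \emph{Intervals that are not calm.} For such an interval $Q$ let $j$ be an index for which $\omega=(\de^{-1}\osc_Qa_j)^{1/j}$ is maximal. Then $\omega\ge\min_QR$. Hence $\osc_Qa_j\ge\de\min_Q|a_j|$, so $Q$ is critical for $a_j$. Moreover, since $a_j$ is bounded,
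\[
\|R\|_Q\le\min_QR+\max_i(\osc_Qa_i)^{1/i}\le2\omega\le C\|a_j\|_Q^{1/j}\le C\|a_j\|_Q^{1/n}.
\]
As $n\ga=s$, we conclude that
\begin{equation}\label{notcalm}
\|R\|_Q^{1/\ga}/|Q|\le CG\quad\text{on }Q.
\end{equation}

\smallskip\noindent
(4) \emph{Calm intervals.} Let $K$ be a maximal calm grid interval, and let $\varrho=\min_KR>0$ be attained at $t_K$. Put $c_j=a_j/\varrho^j$. Then $c(t_K)\in\Sigma$ and $|c-c(t_K)|<\de$ on $K$. By \ref{split},
\[
P_c=P_{\psi_1\circ c}\,P_{\psi_2\circ c}\quad\text{on }K.
\]
The factors have no common root at any point, and $K$ is connected. So $\la/\varrho$ is a root of one fixed factor $P_b$ on all of $K$.

Put $v_K=\varrho^{1/\ga}/|K|$ if $K\ne I$, and $v_K=0$ if $K=I$. We claim that
\[
C\varrho^{-1/\ga}(w+v_K)
\]
is an $(s,k)$-gauge for $c$ on $K$. Since $\varrho\le C$, we have $\varrho^{-j}\le C\varrho^{-n}=C(\varrho^{-1/\ga})^s$ for all $j$. This gives the required bound for $E_k(c;J)$, and also the one for $\osc_Kc$ if $K=I$. If $K\ne I$, then $\osc_Kc\le1=(|K|\varrho^{-1/\ga}v_K)^s$. The claim follows.

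By lemma \ref{gauge}(3) the same function, with larger $C$ and $k$, is a gauge for $b$. It is constant if $w$ is. We apply (1) to $\la/\varrho$ and multiply both sides by $\varrho^{1/\ga}$, to get $D_\ga^K\la\prec_qw+v_K$ on $K$. If $K\ne I$, then $\hat K$ is not calm, and \eqref{notcalm} gives $v_K\le CG$ on $K$. Hence
\begin{equation}\label{calm}
D^K_\ga\la\prec_qw+G\quad\text{on }K.
\end{equation}
The constant is independent of $K$, because only finitely many maps $\psi_i$ occur.

\smallskip\noindent
(5) \emph{Conclusion.} Let $\Omega_r$ be the union of the grid intervals $Q$ with $(\osc_Q\la)^{1/\ga}>r|Q|$. If such a $Q$ is not calm, then $Q\subseteq\{CG>r\}$, by \eqref{notcalm} and $|\la|\le2R$. If it is calm, then it lies in a maximal calm interval $K$, and $D^K_\ga\la>r$ on $Q$. The intervals $K$ do not overlap, so \eqref{calm} yields
\[
|\Omega_r|\le C\int_I\min\{1,(w+G)/r\}^q.
\]

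An arbitrary interval $J\subseteq I$ is covered by at most two grid intervals which meet $J$ and have a common length in $[|J|,A|J|)$. One of them, say $Q$, satisfies $\osc_Q\la\ge\frac12\osc_J\la$, and $J$ lies in the concentric interval $3Q$. Passing to the maximal grid intervals in the definition of $\Omega_r$, we find
\[
|\{D^I_\ga\la>2^{1/\ga}Ar\}|\le3|\Omega_r|.
\]
Thus $D^I_\ga\la\prec_qw+G$. Since $w+G\prec_{s'}w$ and $q>s'$, lemma \ref{dist}(2) gives $D^I_\ga\la\prec_{s'}w$.
\end{proof}

In the following theorems $n\ge2$, the curve $a:I\to\C^n$ is continuous, and $\la:I\to\C$ is any continuous root of $P_a$. We let $\rho>0$ be any number with $\|a_j\|_I\le\rho^j$ for all $j$.

\begin{theorem}\label{main}
Put $w=\max_j(\rho^{n-j}M_{n,n}a_j)^{1/n}$. Then
\[
|\{D_1^I\la>r\}|\le C(n)\int_I\min\{1,w/r\}^{n'}\qquad\text{for all }r>0.
\]
If $w\in L^1(I)$, then $\la$ is absolutely continuous, $|\la'|\le D^I_1\la$ almost everywhere, and
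\[
\|\la'\|_{L^{n',\infty}}\le C(n)\|w\|_{L^{n'}},\qquad\|\la'\|_{L^p}\le C(n,p)\|w\|_{L^p}\quad(1\le p<n').
\]
\end{theorem}

\begin{proof}
Apply proposition \ref{ind} with $s=k=n$ and $B=1$ to the coefficients $a_j/\rho^j$, the gauge $w/\rho$, and the root $\la/\rho$. The remaining assertions follow from lemma \ref{dist}(1) and \eqref{control}.
\end{proof}

\begin{theorem}\label{BV}
Assume that the distributional derivatives $a_j^{(n)}$ are finite measures on the interior of $I$, and denote their total variations by $\Var_Ia_j^{(n-1)}$. Put
\[
[a_j]=|I|^{-1}\osc_Ia_j+|I|^{n-2}\Var_Ia_j^{(n-1)}.
\]
Then $\la$ is absolutely continuous and
\[
\|\la'\|_{L^{n',\infty}(I)}\le C(n)\max_j\big(\rho^{n-j}[a_j]\big)^{1/n}.
\]
\end{theorem}

\begin{proof}
The estimate is invariant under affine changes of $t$ and dilations of $z$. So let $I=[0,1]$ and $\rho=1$. By Taylor's formula, $E_n(a_j;J)\le|J|^{n-1}\Var_Ja_j^{(n-1)}$. The weak type $(1,1)$ inequality for the Hardy--Littlewood maximal function of a measure gives
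\[
|\{M_{n,n}a_j>y\}|\le\min\{1,C[a_j]/y\},\qquad y>0.
\]
It follows that $\|w\|_{L^p}\le C(n,p)\max_j[a_j]^{1/n}$ for all $1\le p<n$. By theorem \ref{main}, $\la$ is absolutely continuous. For $n\ge3$ we have $n'<n$, and the estimate follows as well. The estimate for $n=2$ is proved in \ref{quad}.
\end{proof}

\subsection{The quadratic case}\label{quad}
Let $n=2$, $I=[0,1]$, and $\rho=1$. Put $V(f)=\|f'\|_{L^\infty}+\Var_If'$, so that $V(a_j)\le C[a_j]$. We first show that real valued functions $f$ with $V(f)<\infty$ satisfy
\begin{equation}\label{sq}
|\{(f')^2>r^2|f|\}|\le8V(f)/r^2.
\end{equation}

Suppose that $f$ is a nonconstant polynomial. The zeros of $f'$ divide $I$ into intervals $J$ on which $f$ is strictly monotone, and $\sum_J\|f'\|_J\le V(f)$. Let $E$ be the part of the set in \eqref{sq} that lies in $J$. Then
\[
r|E|\le\int_E\frac{|f'|}{|f|^{1/2}}=\int_{f(E)}\frac{dy}{|y|^{1/2}}\le(8|f(E)|)^{1/2}\le(8\|f'\|_J|E|)^{1/2}.
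\]
So $|E|\le8\|f'\|_J/r^2$, and \eqref{sq} follows by summation. For general $f$ let $f_m'$ be the Bernstein polynomials of a normalized representative of $f'$, and let $f_m(0)=f(0)$. Then $V(f_m)\le V(f)$, $f_m'\to f'$ almost everywhere, and $f_m\to f$ uniformly. Fatou's lemma gives \eqref{sq}.

Now write $\la=a_1/2+\mu$, where $\mu^2=g=a_1^2/4-a_2$. Integration by parts gives $\int_I|a_1'|^2\le2V(a_1)$. This bounds the contribution of $a_1'$ to $\la'$, and it also implies $V(g)\le2V(a_1)+V(a_2)$. At almost every point where $|\mu'|>r$ we have $\mu\ne0$, and so $|g'|^2>4r^2|g|$. Such a point belongs to the set in \eqref{sq} for $f=\operatorname{Re}g$ or for $f=\operatorname{Im}g$. Hence $|\{|\mu'|>r\}|\le16V(g)/r^2$. This completes the proof of theorem \ref{BV}.\qed

\begin{theorem}\label{Hol}
Let $1<s\le n$ and $a_j\in B^s_{\infty,\infty}$. Put $H=\max_j\rho^{n-j}\sup_IM_{s,n}a_j$. Then for all nonoverlapping intervals $J_i\subseteq I$,
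\[
\sum_i(\osc_{J_i}\la)^{n/s}\le C(n,s)\,H^{1/s}\,|I|^{1/s'}\Big(\sum_i|J_i|\Big)^{1/s}.
\]
In particular, $\la$ has finite $n/s$-variation.
\end{theorem}

\begin{proof}
By \ref{spaces}(1), $H$ is finite. Apply proposition \ref{ind} to the coefficients $a_j/\rho^j$ with the constant gauge $(H/\rho^n)^{1/s}$. It gives $\|D^I_{s/n}\la\|_{L^{s',\infty}}\le CH^{1/s}|I|^{1/s'}$. Now use \eqref{control} and the inequality $\int_EF\le s\|F\|_{L^{s',\infty}}|E|^{1/s}$.
\end{proof}

\section{Optimal assumptions on the coefficients}\label{opt}

\subsection{An example}\label{ex}
The following construction is in the spirit of \cite[Example 4.4]{GG}. Let $\phi\ge0$ be smooth, with support in $(0,1)$ and maximum $1$. After an affine change of variable, $I$ is the closure of a union of consecutive intervals $I_l$, $l\ge2$, of lengths $m_l=1/(l\log^2l)$. In $I_l$ we place $N_l=\lfloor2^lm_l\rfloor\ge1$ nonoverlapping intervals $[t_{l,i},t_{l,i}+2^{-l}]$. Given positive numbers $h_l\to0$, put
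\[
g=\sum_lg_l,\qquad g_l(t)=h_l\sum_{i=1}^{N_l}\phi\big(2^l(t-t_{l,i})\big).
\]
The differences of order $n+1$ satisfy
\[
\|\Delta_\tau^{n+1}g_l\|_{L^p}\le Ch_lm_l^{1/p}\min\{1,2^l|\tau|\}^{n+1}.
\]
By the description of Besov spaces by differences and Young's inequality for sequences, it follows for $0<s\le n$ and $1\le p,q\le\infty$ that
\begin{equation}\label{besov}
g\in B^s_{p,q}\qquad\text{if}\qquad\big(2^{ls}h_lm_l^{1/p}\big)_l\in\ell^q.
\end{equation}
Every continuous root of $z^n-g$ has modulus $g^{1/n}$. So its $u$-variation is infinite if $\sum_lN_lh_l^{u/n}=\infty$.

\begin{theorem}\label{class}
Let $n\ge2$, $s>0$, and $1\le p,q\le\infty$. The following conditions are equivalent:
\begin{enumerate}
\item For all continuous $a_1,\dots,a_n\in B^s_{p,q}$, every continuous root of $P_a$ has bounded variation.
\item For all continuous $a_1,\dots,a_n\in B^s_{p,q}$, every continuous root of $P_a$ is absolutely continuous with derivative in $L^{n',\infty}$.
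\item Either $s>n$, or $s=n$ and $q\le p$.
\end{enumerate}
\end{theorem}

\begin{proof}
$(2)\Rightarrow(1)$ is clear.

$(3)\Rightarrow(2)$: We have $B^s_{p,q}\subseteq B^n_{p,p}$, and $B^n_{p,p}=F^n_{p,p}\subseteq F^n_{p,\infty}$ if $p<\infty$. By \ref{spaces}, $M_{n,n}a_j\in L^p\subseteq L^1$. So the function $w$ of theorem \ref{main} belongs to $L^n\subseteq L^{n'}$.

$(1)\Rightarrow(3)$: In \ref{ex} take $h_l=(2^{-l}\log l)^n$. Then
\[
\sum_lN_lh_l^{1/n}\ge\frac12\sum_l\frac1{l\log l}=\infty,
\]
so no continuous root of $z^n-g$ has bounded variation. The sequence in \eqref{besov} decays exponentially if $s<n$. For $s=n$ it equals $l^{-1/p}(\log l)^{n-2/p}$, which lies in $\ell^q$ if $q>p$. Thus (1) fails whenever (3) fails.
\end{proof}

\begin{remark}
By \ref{spaces}(2), theorem \ref{main} also applies to indices below $1$. Coefficients in $F^n_{p,\infty}$ give absolutely continuous roots if $p>1/n$, and the weak $L^{n'}$ estimate if $p\ge1/(n-1)$.

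The exponents in section \ref{AC} cannot be improved.

(1) The curve $z^n-t$ on $[0,1]$ shows that $L^{n',\infty}$ cannot be replaced by $L^{n'}$. It also shows that the power $1/s$ of $\sum_i|J_i|$ in theorem \ref{Hol} cannot be increased.

(2) For $h_l=2^{-ls}$ the function $g$ of \ref{ex} lies in $B^s_{\infty,\infty}$, and the continuous roots of $z^n-g$ have infinite $u$-variation for all $u<n/s$.

(3) In theorem \ref{main}, the condition $w\in L^1$ cannot be relaxed to $w\in L^p$ for all $p<1$. Consider the function $g$ from the proof of theorem \ref{class}. The $n$th derivative of $g_2+\dots+g_{l+1}$ is bounded by $C\log^nl$. The remaining terms are bounded by $Ch_l$, and an interval that meets both $I_l$ and their support has length at least $m_{l+1}\ge2^{-l-1}$. So $w\le C\log l$ on $I_l$, and $\sum_lm_l\log^pl<\infty$ for $p<1$.

(4) The weak $L^{n'}$ estimate fails if $w$ is only assumed to lie in $L^p$ for some $p<n'$. For $z^n-t^\alpha$ on $[0,1]$, $0<\alpha<1$, we have $w\le Ct^{\alpha/n-1}$. This belongs to $L^p$ if $\alpha$ is close to $1$, while $(t^{\alpha/n})'\notin L^{n',\infty}$.
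\end{remark}

\section{Applications}\label{appl}

\begin{theorem}\label{stab}
Let $a^m\to a$ in $W^{n,1}(I,\C^n)$. Let $\la_m$ be continuous roots of $P_{a^m}$ which converge uniformly to $\la$. Then $\la_m'\to\la'$ in $L^p(I)$ for all $1\le p<n'$.
\end{theorem}

This applies in particular to convergence in $C^{n-1,1}$. For convergence in $C^n$ the result is due to Parusi\'nski and Rainer \cite{PR24}, and we follow the outline of their proof.

\begin{proof}
By theorem \ref{BV}, $\la'$ and the $\la_m'$ are uniformly bounded in $L^{n',\infty}$. So it suffices to prove convergence in $L^1$. We use induction on $n$, the case $n=1$ being trivial. Composition with holomorphic maps is continuous on $W^{n,1}$, so we may assume $a_1=a_1^m=0$. Fix $0<\ep<1$.

If $a(t)\ne0$, then $P_{a(t)}$ has two distinct roots. On any sufficiently short interval $J\ni t$, the curves $P_a$ and $P_{a^m}$, for large $m$, split by means of the same holomorphic maps. By uniform convergence, $\la$ and $\la_m$ are roots of corresponding factors. The induction hypothesis gives $\la_m'\to\la'$ in $L^1(J)$.

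Almost every $t$ with $a(t)=0$ is a Lebesgue point of $a^{(n)}$ at which $a',\dots,a^{(n)}$ vanish. For all sufficiently short intervals $J\ni t$ we then have
\[
\int_J|a^{(n)}|<\ep|J|,\qquad\|a\|_J<\ep|J|^n\le1.
\]
For fixed $J$ the same inequalities hold for $a^m$ if $m$ is large. Theorem \ref{BV} on $J$, with $\rho=1$, shows that the integrals of $|\la'|$ and $|\la_m'|$ over $J$ are at most
\[
C|J|^{1/n}(\ep|J|^{n-1})^{1/n}=C\ep^{1/n}|J|.
\]

By Vitali's covering theorem, finitely many disjoint intervals of these two kinds cover $I$ up to a set of measure less than $\ep$. On that set the integrals of $|\la'|$ and $|\la_m'|$ are at most $C\ep^{1/n}$, by the uniform weak bound. Hence $\limsup_m\|\la_m'-\la'\|_{L^1}\le C\ep^{1/n}$, with $C$ independent of $\ep$.
\end{proof}

\begin{corollary}
Let $U\subseteq\R^N$ be a bounded open box, and let $a\in W^{n,1}(U,\C^n)$ be continuous on $\overline U$. Every continuous root $\la:\overline U\to\C$ of $P_a$ belongs to $W^{1,1}(U)$, and $\nabla\la\in L^{n',\infty}(U)$.
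\end{corollary}

\begin{proof}
Theorem \ref{BV} applies on almost every segment $\ell$ crossing $U$ parallel to the $i$th axis. So $\la$ is absolutely continuous on $\ell$, and
\[
r^{n'}|\{x\in\ell:|\partial_i\la(x)|>r\}|\le C\big(1+\|\partial_i^na\|_{L^1(\ell)}\big),
\]
with $C$ independent of $\ell$ and $r$. Integrate over the remaining variables.
\end{proof}

\begin{corollary}
Let $I\ni t\mapsto T(t)$ be a curve of complex $n\times n$ matrices, not necessarily normal, with entries in $W^{n,1}$ or in $B^n_{\infty,\infty}$. Then every continuous eigenvalue of $T$ is absolutely continuous with derivative in $L^{n',\infty}(I)$.
\end{corollary}

\begin{proof}
Both spaces are algebras, so they contain the coefficients of the characteristic polynomial. Apply theorem \ref{BV} or theorem \ref{class}.
\end{proof}

\end{document}
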